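\documentclass[12pt]{article}
\usepackage[a4paper,total={6.3in,8.9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_q}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\lambda}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bX}{\mathbf{X}}

\title{Near-Optimal Extractors for Polynomial Sources\\ over Polynomial-Size Fields}
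\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a deterministic extractor for sources on $\FF_q^n$ that are sampled by polynomials of degree $d$, over every field of size $q\ge\poly(n,d)$. From any such source of min-entropy $k\log q$, it extracts $(1-\delta)k\log q$ bits with error $q^{-\Omega(k)}$, in time $\poly(q)$. The characteristic and the number of variables of the sampler are arbitrary. The extractors of Dvir, Gabizon, and Wigderson~\cite{DGW09} and of Guo, Volk, Jalan, and Zuckerman~\cite{GVJZ23} need a field of size exponential in $k$ to output $\Omega(k\log q)$ bits, and their error is $q^{-O(1)}$. Parameters like ours were previously known for $d=1$, by a recent result of Chattopadhyay~\cite{Cha26}.

The main ingredient is a square-root cancellation estimate for explicit characters of a product of elliptic curves, which needs no smoothness assumption. We also obtain extractors over polynomial-size fields in the original model of~\cite{DGW09}, where entropy is measured by the rank of the Jacobian.
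\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}

A \emph{deterministic extractor} for a class of distributions on a set $\Sigma^n$ is a single function $\Ext\colon\Sigma^n\to\{0,1\}^m$ that turns every distribution in the class into a nearly uniform one. No such function exists for the class of all distributions of high min-entropy,\footnote{The min-entropy of $\bX$ is $\min_{\bx}\log(1/\Pr[\bX=\bx])$. Logarithms are to base $2$.} so one has to assume something about how the source is generated. In the algebraic setting, the basic assumption is that it is generated by \emph{low-degree polynomials}.

\begin{definition}
A \emph{degree-$d$ polynomial source} on $\FF_q^n$ is a random variable $\bX=P(\by)$, where $\by$ is uniform in $\FF_q^r$ for some $r$, and $P=(P_1,\dots,P_n)$ consists of polynomials over $\FF_q$ of total degree at most $d$. A function $\Ext\colon\FF_q^n\to\{0,1\}^m$ is an \emph{extractor with error $\eps$} for a class of sources if every $\bX$ in the class satisfies
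\[
\Pr[\Ext(\bX)\in A]\le |A|\,2^{-m}+\eps\qquad\text{for all }A\subseteq\{0,1\}^m .
\]
\end{definition}

We write the min-entropy as $k\log q$. The goals are a small field, an output length close to $k\log q$, and a small error. For integers $k<n$, the error is $\Omega(q^{-k/2})$ already when $d=1$ (see~\cite{Cha26}), so error $q^{-\Omega(k)}$ is optimal up to the constant in the exponent.

\paragraph{Affine sources.} The case $d=1$ is by now well understood over large fields. Gabizon and Raz~\cite{GR08} extract almost all of the entropy when $q\ge\poly(n)$, with error inverse polynomial in $q$. Bourgain, Dvir, and Leeman~\cite{BDL16} obtained error $q^{-\Omega(k)}$ over most prime fields of size $n^{\Omega(\log\log n)}$, and~\cite{GVJZ23} extended this to all such prime fields. Very recently, Chattopadhyay~\cite{Cha26} obtained $(1-\delta)k$ field elements with error $q^{-\Omega(k)}$ over every field of size $q\ge\poly(n)$. The low-error analyses use the echelon form of a subspace to produce a nondegenerate exponential sum.

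\paragraph{Sources of higher degree.} Polynomial sources were introduced by Dvir, Gabizon, and Wigderson~\cite{DGW09}. When the Jacobian of $P$ has rank $k$, they extract a constant fraction of the entropy over prime fields of size $\poly(n,d)^k$. Guo, Volk, Jalan, and Zuckerman~\cite{GVJZ23} handle arbitrary characteristic and a wider class of sources, and extract almost all of the entropy. For polynomial sources they need $q\ge(nd^k/\eps)^{c}$, where $c$ is a large constant. Hence, for $d\ge2$, their output has only $O(\log^2q)$ bits however large the entropy is, and the error does not improve with $k$. They point out that their degree parameter can be exponential, and name the reduction of the field size as the main open challenge.

Smaller fields have been reached in special cases. Ben-Sasson and Gabizon~\cite{BG13} work in small characteristic $p$, with a field size of the form $(pd)^{O(n/k)}/\eps^2$. Over $\FF_2$ there are extractors for very high min-entropy~\cite{CGG24} and for quadratic sources~\cite{CGZ26}. These results concern a different regime from ours.

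\subsection{Our Result}

We remove the exponential dependence of the field size on $k$, and at the same time make the error exponentially small.

\begin{theorem}[see also Theorem~\ref{thm:main}]\label{thm:intro}
For every $\delta\in(0,1/2]$ there is a constant $C$ such that the following holds. Let $n,d\ge1$ be integers, let $k\in[1/2,n]$ be real, and let $q\ge(2nd)^C$ be a prime power. Then there is an extractor
\[
\Ext\colon\FF_q^n\to\{0,1\}^m,\qquad m=\lfloor(1-\delta)k\log q\rfloor,
\]
with error $q^{-\delta k/12}$ for degree-$d$ polynomial sources of min-entropy at least $k\log q$. It can be constructed and evaluated deterministically in time $\poly(q)$.
\end{theorem}

Beyond its degree, the only assumption on the source is its min-entropy. In particular, the theorem covers all sources sampled by arithmetic circuits of polynomial degree, over fields of polynomial size. We stress that the running time is polynomial in $q$ and not in $\log q$. This is polynomial time in the regime $q=\poly(n)$ that we address, but for much larger fields the earlier extractors are faster.

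\medskip
Our second result treats the model of~\cite{DGW09}.

\begin{corollary}\label{cor:rank}
For every $\delta\in(0,1/2]$ there is a constant $C$ such that for all integers $d\ge1$ and $1\le\kappa\le n$, and every prime power $q\ge(2nd)^C$, the following holds. There is an extractor, computable in time $\poly(q)$, for degree-$d$ polynomial sources on $\FF_q^n$ whose Jacobian has rank at least $\kappa$. It outputs $\lfloor(1-\delta)\kappa\log q\rfloor$ bits and has error $2\kappa d/q+q^{-\delta\kappa/32}$.
\end{corollary}

An error of about $1/q$ cannot be avoided in this model: the source $(y_0y_1,\dots,y_0y_\kappa)$ has rank $\kappa$ and vanishes with probability at least $1/q$.

\subsection{Proof Overview}

The earlier analyses for $d\ge2$ apply the Weil bound to curves and estimate the size of fibers by B\'ezout's theorem. They save a factor of $\sqrt q$ and lose a factor of $d^k$, which is why $q$ must be exponential. We also lose a factor exponential in $k$, namely $\poly(n,d)^{k}$, but we save about $q^{k/2}$. The difficulty is to get this saving for every $P$, with no control over its singularities.

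Restricting $P$ to a random affine subspace, in the spirit of the input reduction of~\cite{CGG24}, lets us assume that it has $N=\lceil k\rceil$ variables. The extractor then has three steps: it condenses the source to $O(N)$ field elements, takes a discrete logarithm of each element on its own elliptic curve, and outputs a Reed--Solomon syndrome of the logarithms.

\subsubsection{The condenser}
We use the map $\varphi_i(\bx)=\sum_jc_{ij}x_j^{e_j}$ of Dvir, Koll\'ar, and Lovett~\cite{DKL14}, which also underlies the rank extractor of~\cite{GVJZ23}. In those works the exponents $e_j$ exceed the degree of the variety at hand, and for the image of $P$ this degree can be $d^N$. However, any $2N$ coordinates of $P$ satisfy a relation of individual degree only $2Nd$. So, at the price of more outputs, exponents of size $\poly(n,d)$ suffice.

Min-entropy limits the number of rational points in a fiber of $P$, whereas a cohomological estimate needs a bound on its dimension. The two can differ, as the example of a norm form shows. We therefore remove the fibers of large dimension. The set of values with a large fiber need not be defined by equations of low degree, but we show that it lies in a slightly larger set that is. That set has few rational points, so the source rarely meets it.

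\subsubsection{Square-root cancellation from Galois conjugates}
Generic vanishing theorems~\cite{GL96,BSS18,FFK21} say that a sum over a subvariety of a commutative algebraic group has square-root cancellation for \emph{most} characters. We need one character that works for all our subvarieties. We take a product of $h=O(N)$ characters whose orders are distinct primes of size about $\ell$.

Such a character has about $\ell^h$ Galois conjugates. If its sum has a Frobenius eigenvalue that is too large by a factor of $q^{c/2}$, then so do the sums of all its conjugates. All these eigenvalues occur in the high-degree cohomology of a single cover. By a Lefschetz theorem, this cohomology is controlled by a linear section of codimension $c$, whose total Betti number is at most $\poly(n,d)^N\ell^{h-c}$. Therefore $\ell^c\le\poly(n,d)^N$. For $\ell=q^{1/8}$, this gives $q^{c/2}\le\poly(n,d)^N$, a loss that we can afford.

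Playing a large multiplicity against an upper bound for a cover is an idea familiar from Sarnak and Xue~\cite{SX91}. Torsion characters were used to study Betti numbers of abelian covers by Sarnak and Adams~\cite{SA94}; see also~\cite{BSS18}.

\subsubsection{Why elliptic curves}
The argument needs many distinct primes that divide orders of groups over $\FF_q$. The group $\FF_q^\times$ has only $O(\log q)$ prime divisors. As in Lenstra's factoring method~\cite{Len87}, elliptic curves provide as many group orders as we like. We pair each curve with its quadratic twist, so that every field element is the $x$-coordinate of a rational point.

\section{Preliminaries}

Boldface letters denote vectors, $p$ is the characteristic of $\FF_q$, and $e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. Varieties may be reducible. Fibers, components, and dimensions are taken over $\Fbar$. For a map $\Phi=(\Phi_1,\dots,\Phi_h)$ and $I\subseteq[h]$, we write $\Phi_I=(\Phi_i)_{i\in I}$. Elliptic curves are given by Weierstrass equations in $(x,v)$, in which $v^2$ may have any nonzero coefficient. The function $x$ has degree two, satisfies $x(-R)=x(R)$, and has its only pole at the origin.

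\subsection{Elementary Tools}

\begin{lemma}[B\'ezout; see~\cite{Hei83}]\label{lem:bezout}
A closed subset of $\Aff^N$ defined by polynomials of degree at most $D\ge1$ has at most $D^N$ irreducible components.
\end{lemma}

\begin{lemma}\label{lem:ann}
Let $g_1,\dots,g_u$ be polynomials of degree at most $D\ge1$ in $v<u$ variables over a field. If $T$ is a positive integer with $(T+1)^{u-v}>(uD)^v$, then $Q(g_1,\dots,g_u)=0$ for some nonzero polynomial $Q$ of degree at most $T$ in each variable.
\end{lemma}
\begin{proof}
The $(T+1)^u$ products $\prod_i g_i^{a_i}$ with $0\le a_i\le T$ lie in a space of dimension at most $(uDT+1)^v\le(uD)^v(T+1)^v<(T+1)^u$.
\end{proof}

\begin{lemma}[XOR lemma]\label{lem:xor}
Let $\mu$ be a measure of total mass at most $1$ on a finite abelian group $G$. If $|\sum_g\mu(g)\chi(g)|\le\beta$ for every nontrivial character $\chi$, then $\mu(A)\le|A|/|G|+\beta\sqrt{|G|}$ for every $A\subseteq G$.
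\end{lemma}
\begin{proof}
By Parseval's identity, $\sum_g(\mu(g)-\mu(G)/|G|)^2\le\beta^2$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Prior Results}

Fix a prime $\lambda\ne p$, and embeddings of $\overline{\mathbb Q}$ in $\Ql$ and in $\mathbb C$. Cohomology is taken over $\Fbar$. We write $b^a(Y)=\dim H^a_c(Y,\Ql)$ and $b(Y)=\sum_ab^a(Y)$. For a closed subset $Y'\subseteq Y$, the excision sequence gives $b(Y)\le b(Y')+b(Y\setminus Y')$ and $b(Y\setminus Y')\le b(Y)+b(Y')$. An algebraic number has \emph{weight} $w$ if all its complex conjugates have absolute value $q^{w/2}$.

\begin{theorem}[Grothendieck, Deligne; \cite{Del77} and {\cite[\S3.3]{Del80}}]\label{thm:deligne}
Let $Y$ be a variety over $\FF_q$ of dimension at most $N$, and let $\mathcal L$ be a lisse sheaf of rank one and finite order on $Y$. For every $j\ge1$, the sum of the Frobenius traces of $\mathcal L$ over $Y(\FF_{q^j})$ equals
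\[
\sum_{a=0}^{2N}(-1)^a\operatorname{Tr}\bigl(\mathrm{Fr}^j\mid H_c^a(Y,\mathcal L)\bigr).
\]
Every eigenvalue of $\mathrm{Fr}$ on $H^a_c(Y,\mathcal L)$ is an algebraic number of integer weight at most $a$.
\end{theorem}

Let $\mathcal L_\psi(g)$ be the Artin--Schreier sheaf of a function $g$, for a nontrivial character $\psi$ of $\FF_p$. The next bound builds on work of Adolphson and Sperber and of Katz.

\begin{theorem}[Wan and Zhang {\cite[\S1.3]{WZ25}}]\label{thm:wz}
Let $g$ be a Laurent polynomial in $s$ variables over $\Fbar$, and let $\Pi$ be the convex hull of the origin and the exponent vectors of $g$. If $\dim\Pi=s$, then
\[
\sum_a\dim H_c^a(\mathbb G_m^s,\mathcal L_\psi(g))\le2^s\,s!\operatorname{Vol}(\Pi).
\]
\end{theorem}

\begin{theorem}[Deuring, Waterhouse {\cite[Theorem 4.1]{Wat69}}]\label{thm:wat}
For every integer $a$ with $p\nmid a$ and $|a|\le2\sqrt q$, there is an ordinary elliptic curve over $\FF_q$ with $q+1-a$ rational points.
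\end{theorem}

\subsection{Betti Numbers}

We need a bound that charges each variable only for its own degree.

\begin{lemma}\label{lem:betti}
Let $V\subseteq\Aff^s$ be defined by polynomials of degree at most $D_i$ in the $i$th variable, where the $D_i$ are positive integers. Then $b(V)\le4^{2s+1}(2s+1)!\prod_iD_i$.
\end{lemma}
\begin{proof}
The set $V$ is cut out by $s+1$ general linear combinations $F_0,\dots,F_s$ of its equations. Let $g=\sum_jw_jF_j$, with new variables $w_j$. Project $\Aff^{2s+1}$ to $\Aff^s$. On a fiber, $g$ is a linear form in the $w_j$, and the compactly supported cohomology of $\mathcal L_\psi(g)$ vanishes unless this form is zero. Hence $H^a_c(V,\Ql)\cong H_c^{a+2s+2}(\Aff^{2s+1},\mathcal L_\psi(g))$, up to a Tate twist.

Partition $\Aff^{2s+1}$ into its $2^{2s+1}$ coordinate tori. On a torus of dimension $s'$, the polytope $\Pi$ of $g$ lies in a box with a vertex at the origin, positive integer sides, and volume at most $\prod_iD_i$. If $\dim\Pi=s'$, Theorem~\ref{thm:wz} bounds the total Betti number on this torus by $2^{s'}s'!\prod_iD_i$.

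The same bound holds if $\dim\Pi=s''<s'$. Indeed, after a monomial change of coordinates, $g$ depends on $s''$ variables, and the other variables contribute a factor of $2^{s'-s''}$. Adjoining $s'-s''$ suitable unit vectors to $\Pi$ gives a full-dimensional lattice polytope inside the box, whose normalized volume is at least that of $\Pi$. Summing over the tori proves the lemma.
\end{proof}

The next lemma is a form of Deligne's weak Lefschetz theorem for general hyperplanes (see~\cite{Kat93,WZ25}). We recall the argument.

\begin{lemma}\label{lem:lef}
Let $f\colon Y\to\Aff^s$ be a morphism, where $\dim Y\le N$ and all fibers have dimension at most $N-t$. For every $0\le c\le s$ there is an affine subspace $\Lambda\subseteq\Aff^s$ of codimension $c$, defined over $\Fbar$, such that
\[
b^a(Y)\le b^{a-2c}(f^{-1}(\Lambda))\qquad\text{for all }a\ge2N-t+c.
\]
\end{lemma}
\begin{proof}
Say that a constructible complex $\mathcal K$ has \emph{level} $w$ if the support of $\mathcal H^a(\mathcal K)$ has dimension at most $w-a$ for every $a$. A stalk of $R^af_!\Ql$ vanishes unless the corresponding fiber has dimension at least $a/2$. This forces $a/2\le N-t$, and confines the support to dimension at most $N-a/2\le2N-t-a$. So $Rf_!\Ql$ has level $2N-t$.

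Let $\mathcal K$ have level $w$ on an affine space, and extend it by zero to the projective closure $\mathbb P$. Let $\iota\colon H\to\mathbb P$ be a general hyperplane. Then $\iota^*\mathcal K$ has level $w-1$. Also $\iota^!\mathcal K\cong\iota^*\mathcal K(-1)[-2]$. This holds for the universal hyperplane, which is smooth over $\mathbb P$, and it passes to a general one by generic base change~\cite[Th.~finitude]{Del77}. Since $\mathbb P\setminus H$ is affine, Artin's vanishing theorem gives $H^a(\mathbb P\setminus H,\mathcal K)=0$ for $a>w$. Hence the Gysin map $H^{a-2}(H,\iota^*\mathcal K)(-1)\to H^a(\mathbb P,\mathcal K)$ is onto for $a>w$.

Apply this $c$ times, starting from $Rf_!\Ql$, and use proper base change. Each step lowers the degree by two and the level by one, so all the steps are valid when $a\ge2N-t+c$.
\end{proof}

\section{A Condenser for Polynomial Sources}\label{sec:condenser}

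In this section we map the source to $O(k)$ field elements while keeping the fibers small. Fix $\delta,n,d,k,q$ as in Theorem~\ref{thm:intro}, and set
\[
\gamma=\delta/11,\quad N=\lceil k\rceil,\quad h=40N,\quad t=\lfloor(1-4\gamma)k\rfloor+1,\quad K=2nd\log q .
\]
Note that $1\le t\le N\le\min\{n,2k\}$. Implicit constants may depend on $\delta$, but not on $C$. By taking $C$ large, we may assume that $q$ is large, and that each of the finitely many quantities $K^{O(N)}$ below is at most $q^{\gamma k}$.

\subsection{The Map}

Let $e_1,\dots,e_n$ be the $n$ smallest primes greater than $2Nd$, and let $D=d\max_je_j=K^{O(1)}$. Let $(c_{ij})$ be an $h\times n$ Cauchy matrix over $\FF_q$, so that all its square submatrices are invertible. It exists since $q\ge h+n$. Define $\varphi\colon\Aff^n\to\Aff^h$ by
\begin{equation}\label{eq:phi}
\varphi_i(\bx)=\sum_{j=1}^nc_{ij}x_j^{e_j}.
\end{equation}
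For the rest of this section, $P\colon\Aff^N\to\Aff^n$ is a polynomial map over $\FF_q$ of degree at most $d$, and $\Phi=\varphi\circ P$. Thus $\Phi$ has degree at most $D$. The following proof adapts the pole-order argument of~\cite{DKL14}.

\begin{lemma}\label{lem:finite}
If $I\subseteq[h]$ and $|I|\ge2N$, then $P$ is constant on every irreducible component of every fiber of $\Phi_I$.
\end{lemma}
\begin{proof}
Any two points of an irreducible variety lie on an irreducible curve inside it. So if the lemma fails, there is an irreducible curve on which $\Phi_I$ is constant and $P$ is not. Let $x_j$ be the restriction of $P_j$ to this curve. Choose a place of its function field at which some $x_j$ has a pole, and let $\pi$ be a uniformizer there.

Let $\mu=\max_j(-e_j\ord x_j)>0$. Let $\beta_j$ be the coefficient of $\pi^{-\mu}$ in $x_j^{e_j}$, and let $J=\{j:\beta_j\ne0\}$, which is nonempty. Since $\Phi_I$ is constant on the curve, $\sum_{j\in J}c_{ij}\beta_j=0$ for all $i\in I$. By the choice of the matrix, $|J|>|I|\ge2N$.

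Choose $J'\subseteq J$ of size $2N$. By Lemma~\ref{lem:ann}, the polynomials $(P_j)_{j\in J'}$ satisfy a nonzero relation $Q$ of individual degree at most $2Nd$. A monomial $\prod_{j\in J'}x_j^{a_j}$ of $Q$ has order $-\mu\sum_ja_j/e_j$. If the exponents $(a_j)$ and $(a_j')$ give the same order, then $e_j$ divides $a_j-a'_j$ for every $j$, because the $e_j$ are distinct primes. As $e_j>2Nd$, the exponents are equal. So the terms of $Q$ have distinct orders and cannot sum to zero, a contradiction.
\end{proof}

\subsection{Removing the Large Fibers}

\begin{proposition}\label{prop:open}
There is an open set $\Omega\subseteq\Aff^N$, whose complement is defined by polynomials over $\FF_q$ of degree $K^{O(1)}$, with the following properties.
\begin{enumerate}
\item For every $I\subseteq[h]$ with $|I|\ge2N$, all fibers of $\Phi_I|_\Omega$ have dimension at most $N-t$.
\item The map $P$ takes at most $q^{(1-2\gamma)k}$ values on $\FF_q^N\setminus\Omega$.
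\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z=\{\bz\in\Fbar^{\,h}:\dim\Phi^{-1}(\bz)>N-t\}$. Set
\[
s=\lceil\gamma k\rceil,\qquad u=t-1+s,\qquad T=(hD)^{\lceil1/\gamma\rceil}=K^{O(1)} .
\]
Then $u\le h$ and $u-1\le(1-3\gamma)k$. Since $t-1\le s/\gamma$, we also have $(T+1)^s>(uD)^{t-1}$.

We first show that for every $J\subseteq[h]$ of size $u$, some nonzero $Q_J\in\FF_q[z_j:j\in J]$ of individual degree at most $T$ vanishes on $Z$. Let $\Lambda\subseteq\Aff^N$ be the generic affine subspace of dimension $t-1$. It is parametrized by an affine map whose coefficients are algebraically independent over $\Fbar$, and lie in an algebraically closed extension $\mathbb K$. Over $\mathbb K$, the subspace $\Lambda$ meets every variety that is defined over $\Fbar$ and has dimension at least $N-t+1$. Therefore $Z\subseteq\Phi(\Lambda(\mathbb K))$. Lemma~\ref{lem:ann}, applied to $\Phi_J|_\Lambda$, gives the desired polynomial with coefficients in $\mathbb K$.

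Expanding its coefficients in a basis of $\mathbb K$ over $\Fbar$ gives such a polynomial over a finite extension of $\FF_q$. As $Z$ is stable under the Galois group of $\FF_q$, all conjugates of this polynomial vanish on $Z$. We take $Q_J$ to be the coefficientwise trace of a scalar multiple of it, chosen so that the trace is nonzero.

Let $W\subseteq\Aff^h$ be the common zero set of the $Q_J$, and let $\Omega=\Aff^N\setminus\Phi^{-1}(W)$. The complement of $\Omega$ is defined by the polynomials $Q_J\circ\Phi$, of degree at most $hTD$.

For the first property, consider a component of a fiber of $\Phi_I$ that meets $\Omega$. By Lemma~\ref{lem:finite}, it is contained in a fiber $\Phi^{-1}(\bz)$. Here $\bz\notin W$, so $\bz\notin Z$, and the component has dimension at most $N-t$.

For the second property, fix a monomial order. The size of $W(\FF_q)$ equals the number of monomials that are not leading monomials of polynomials vanishing on $W(\FF_q)$. In such a monomial, all exponents are less than $q$. Moreover, at most $u-1$ exponents are $T$ or more, because the leading monomial of $Q_J$ divides $\prod_{j\in J}z_j^T$. Hence $|W(\FF_q)|\le2^hT^hq^{u-1}$. By Lemmas~\ref{lem:bezout} and~\ref{lem:finite}, $P$ takes at most $D^N$ values on each fiber of $\Phi$. So the number of values is at most $K^{O(N)}q^{(1-3\gamma)k}\le q^{(1-2\gamma)k}$.
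\end{proof}

\section{Character Sums on Products of Elliptic Curves}\label{sec:sums}

In this section we prove the estimate on which the extractor rests. It does not depend on the particular choices made in Section~\ref{sec:condenser}.

\begin{proposition}\label{prop:sum}
Let $1\le t\le N\le h$ and $\Delta\ge1$ be integers, and let $\ell=q^{1/8}$. Let $\Phi\colon\Aff^N\to\Aff^h$ be a polynomial map and let $\Omega\subseteq\Aff^N$ be open. Assume that $\Phi$ and the complement of $\Omega$ are defined by polynomials over $\FF_q$ of degree at most $\Delta$.

For $i\in[h]$, let $E_i$ be an elliptic curve over $\FF_q$ and let $\chi_i$ be a character of $E_i(\FF_q)$. Let $I=\{i:\chi_i\ne1\}$, and assume the following.
\begin{enumerate}
\item The orders $\ell_i$ of the characters $\chi_i$, for $i\in I$, are distinct primes in $[\ell,2\ell]$.
\item $|I|\ge N$, and all fibers of $\Phi_I|_\Omega$ have dimension at most $N-t$.
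\end{enumerate}
Then, with an absolute implicit constant,
\[
\Biggl|\sum_{\by\in\Omega(\FF_q)}\ \prod_{i=1}^h\ \sum_{\substack{R\in E_i(\FF_q)\\x(R)=\Phi_i(\by)}}\chi_i(R)\Biggr|\le(2h\Delta)^{O(h)}\,q^{N-t/2}.
\]
\end{proposition}

\subsection{The Cover and the Conjugates}

Let
\[
Y=\Bigl\{(\by,R_1,\dots,R_h)\in\Omega\times\prod_iE_i:\ x(R_i)=\Phi_i(\by)\text{ for all }i\Bigr\}.
\]
It is finite over $\Omega$, so $\dim Y\le N$. Let $G_i=E_i(\FF_q)/\ker\chi_i$. The group $G=\prod_iG_i$ is cyclic of order $L=\prod_{i\in I}\ell_i$, and $\chi=\prod_i\chi_i$ is a character of $G$ of order $L$. For a character $\eta=\prod_i\eta_i$ of $G$ and $j\ge1$, put
\[
S_j(\eta)=\sum_{(\by,R_1,\dots,R_h)\in Y(\FF_{q^j})}\ \prod_i\eta_i(\operatorname{Tr}R_i),
\]
where $\operatorname{Tr}\colon E_i(\FF_{q^j})\to E_i(\FF_q)$ sums the $j$ Frobenius images of a point. Our goal is to bound $S_1(\chi)$.

The Lang isogeny $\mathrm{Fr}-1\colon E_i\to E_i$ is \'etale, with kernel $E_i(\FF_q)$. It therefore factors through an \'etale isogeny $\pi_i\colon E_i'=E_i/\ker\chi_i\to E_i$ with Galois group $G_i$. For $i\notin I$ this is an isomorphism, and we identify $E_i'$ with $E_i$. Pulling $\prod_i\pi_i$ back to $Y$ gives the \'etale $G$-cover
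\[
\widetilde Y=\Bigl\{(\by,R'_1,\dots,R'_h)\in\Omega\times\prod_iE'_i:\ x(\pi_iR'_i)=\Phi_i(\by)\text{ for all }i\Bigr\}.
\]
The direct image of $\Ql$ under this cover is the sum of rank-one sheaves $\mathcal L_\eta$, one for each character $\eta$ of $G$, and $\mathcal L_\eta$ has trace function $\prod_i\eta_i(\operatorname{Tr}R_i)$ \cite[Sommes trig., \S1]{Del77}. Thus
\begin{equation}\label{eq:decomp}
H_c^a(\widetilde Y,\Ql)=\bigoplus_\eta H_c^a(Y,\mathcal L_\eta).
\end{equation}

By Theorem~\ref{thm:deligne}, for all $j\ge1$ we have
\begin{equation}\label{eq:eigen}
S_j(\eta)=\sum_\alpha n_\eta(\alpha)\,\alpha^j .
\end{equation}
Here $\alpha$ ranges over finitely many nonzero algebraic numbers of integer weight at most $2N$, and the integer $n_\eta(\alpha)$ is the alternating sum of the multiplicities of $\alpha$ on the groups $H^a_c(Y,\mathcal L_\eta)$. By the Vandermonde determinant, the sequence $(S_j(\eta))_{j\ge1}$ determines the function $n_\eta$. Let $\nu(w)$ be the sum of $|n_\chi(\alpha)|$ over all $\alpha$ of weight at least $w$.

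\begin{claim}\label{claim:lower}
For every integer $w$, we have $(\ell/2)^{|I|}\,\nu(w)\le\sum_{a\ge w}b^a(\widetilde Y)$.
\end{claim}
\begin{proof}
Let $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, and let $\eta=\sigma\circ\chi$. Then $S_j(\eta)=\sigma(S_j(\chi))$ for all $j$. By uniqueness in~\eqref{eq:eigen}, $n_\eta(\sigma\alpha)=n_\chi(\alpha)$. The numbers $\alpha$ and $\sigma\alpha$ have the same weight, and eigenvalues of weight at least $w$ occur only in degrees $a\ge w$. Therefore
\[
\sum_{a\ge w}\dim H^a_c(Y,\mathcal L_\eta)\ge\nu(w).
\]
As $\sigma$ varies, $\eta$ runs over $\prod_{i\in I}(\ell_i-1)\ge(\ell/2)^{|I|}$ distinct characters. Sum over them and use~\eqref{eq:decomp}.
\end{proof}

\subsection{The Cohomology of the Cover}

\begin{claim}\label{claim:upper}
There is $B_0=(2h\Delta)^{O(h)}$ such that $b(\widetilde Y)\le B_0\,\ell^{|I|}$ and, for all $1\le c\le t$,
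\[
\sum_{a\ge2N-t+c}b^a(\widetilde Y)\le B_0\,\ell^{|I|-c}.
\]
\end{claim}
\begin{proof}
Let $(u_i,v_i)$ be Weierstrass coordinates on $E_i'$. The function $x\circ\pi_i$ is even and has degree $2|G_i|$. So it equals $A_i(u_i)/B_i(u_i)$, for coprime polynomials $A_i,B_i$ of degree at most $|G_i|$. At a point of $\widetilde Y$, no $R'_i$ is the origin, since $x(\pi_iR_i')$ is finite. Hence $\widetilde Y$ is the subset of $\Omega\times\Aff^{2h}$ defined by the $h$ Weierstrass equations and the $h$ equations
\[
A_i(u_i)=\Phi_i(\by)\,B_i(u_i).
\]

Consider the map $f=(u_i)_{i\in I}\colon\widetilde Y\to\Aff^{|I|}$. Its value determines $\Phi_I(\by)$, and $\widetilde Y$ is finite over $\Omega$. So the fibers of $f$ have dimension at most $N-t$. Let $0\le c\le t$, and note that $t\le|I|$. Let $\Lambda$ be the subspace given by Lemma~\ref{lem:lef}; for $c=0$ it is the whole space. It suffices to show that $b(f^{-1}(\Lambda))\le B_0\ell^{|I|-c}$.

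Parametrize $\Lambda$ by $|I|-c$ variables, and substitute for $(u_i)_{i\in I}$. Then $f^{-1}(\Lambda)$ is a difference of two closed subsets of an affine space of dimension at most $N+2h\le3h$. Their equations have degree at most $\max\{3,2\ell\}\le4\ell$ in each of the $|I|-c$ parameters. In each remaining variable, that is, in the coordinates of $\by$, the $v_i$, and the $u_i$ with $i\notin I$, they have degree at most $\Delta+2$. By Lemma~\ref{lem:betti},
\[
b(f^{-1}(\Lambda))\le2\cdot4^{6h+1}(6h+1)!\,(\Delta+2)^{3h}(4\ell)^{|I|-c}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sum}]
Let $B=2^hB_0$, where we may assume $B_0\ge1$. The two claims give
\[
\sum_\alpha|n_\chi(\alpha)|\le B,\qquad\text{and}\qquad\nu(2N-t+c)\le B\,\ell^{-c}\quad\text{for }1\le c\le t .
\]
Suppose that $n_\chi(\alpha)\ne0$ and that $\alpha$ has weight $2N-t+c$ with $c\ge1$. Then $c\le t$, as all weights are at most $2N$. Since $\nu(2N-t+c)\ge1$, we get $\ell^c\le B$, and so $q^{c/2}=\ell^{4c}\le B^4$. Thus every $\alpha$ with $n_\chi(\alpha)\neq0$ satisfies $|\alpha|\le B^4q^{N-t/2}$. By~\eqref{eq:eigen}, $|S_1(\chi)|\le B^5q^{N-t/2}$.
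\end{proof}

\section{Our Extractor Construction}\label{sec:construction}

We return to the parameters of Section~\ref{sec:condenser}, and let $\ell=q^{1/8}$. Besides the condenser $\varphi$ of~\eqref{eq:phi}, the construction uses three objects.

\begin{enumerate}
\item \emph{Curves.} Choose $2h$ distinct odd primes $\ell_i^+,\ell_i^-\in[\ell,2\ell]$, for $i\in[h]$, all different from $p$. There are enough of them by Chebyshev's estimate, since $h\le40q^{1/C}$. The congruences
\[
a_i\equiv q+1\pmod{\ell_i^+},\qquad a_i\equiv-(q+1)\pmod{\ell_i^-}
\]
have two solutions in $[1,2\ell_i^+\ell_i^-]$, at least one of which is not divisible by $p$. Fix such a solution. As $a_i\le8\ell^2\le2\sqrt q$, Theorem~\ref{thm:wat} gives an ordinary curve $E_i^+$ with $q+1-a_i$ points.

Let $E_i^-$ be its quadratic twist, written as follows. For odd $q$, the curves are $v^2=F(x)$ and $\theta v^2=F(x)$, where $\theta$ is a nonsquare. For even $q$, they are $v^2+xv=F(x)$ and $v^2+xv=F(x)+\theta x^2$, where $\theta$ has absolute trace $1$. In both cases, every $z\in\FF_q$ is the $x$-coordinate of exactly two points of the disjoint union $E_i^+(\FF_q)\sqcup E_i^-(\FF_q)$. In particular, $E_i^-$ has $q+1+a_i$ points. We can therefore fix surjective homomorphisms
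\[
g_i^\pm\colon E_i^\pm(\FF_q)\to\ZZ/\ell_i^\pm\ZZ .
\]

\item \emph{Logarithms.} For a residue $a$ modulo an odd number, let $|a|$ be the least absolute value of an integer that represents it. For $z\in\FF_q$, pick a sign $\epsilon$ and a point $R\in E_i^\epsilon(\FF_q)$ with $x(R)=z$, and set
\[
\mathsf{lg}_i(z)=|g_i^\epsilon(R)|.
\]
The choice does not matter. If the two points above $z$ lie on the same curve, they are $R$ and $-R$. Otherwise both have order two, and both give the value $0$.

\item \emph{Modulus.} Let $M$ be the least prime that is at least $q^{(1-10\gamma)k/(16N)}$. By Bertrand's postulate, and since $1/2\le k/N\le1$ and $10\gamma<1/2$,
\begin{equation}\label{eq:M}
h<q^{1/64}\le M\le2q^{1/16},\qquad q^{(1-10\gamma)k}\le M^{16N}\le2^{16N}q^{(1-10\gamma)k}.
\end{equation}
\end{enumerate}

Define $\Ext_0\colon\FF_q^n\to(\ZZ/M\ZZ)^{16N}$ by
\begin{equation}\label{eq:ext}
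\Ext_0(\bx)_j=\sum_{i=1}^hi^{\,j}\cdot\mathsf{lg}_i(\varphi_i(\bx))\bmod M,\qquad0\le j<16N .
\end{equation}
To obtain $\Ext(\bx)$, read $\Ext_0(\bx)$ as an integer in base $M$ and reduce it modulo $2^m$, where $m=\lfloor(1-\delta)k\log q\rfloor$.

The curves can be found by enumerating all Weierstrass equations and counting points, and the homomorphisms can be tabulated by listing the group elements. As $n,d\le q$, the construction and the evaluation of $\Ext$ take deterministic time $\poly(q)$.

We begin the analysis with the Fourier expansion of the logarithms.

\begin{lemma}\label{lem:fourier}
Let $\ell'\in[\ell,2\ell]$ be odd and let $\tau\in\ZZ/M\ZZ$. For $a\in\ZZ/\ell'\ZZ$, write
\[
e(\tau|a|/M)=\sum_{\xi\in\ZZ/\ell'\ZZ}\widehat w(\xi)\,e(\xi a/\ell').
\]
Then $|\widehat w(0)|\le1$ and $\sum_\xi|\widehat w(\xi)|\le10\log q$. If $\tau\ne0$, then $|\widehat w(0)|\le q^{-1/20}$.
\end{lemma}
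\begin{proof}
The first bound is clear. We have
\[
\ell'\,\widehat w(\xi)=\sum_{a=0}^{(\ell'-1)/2}e\bigl((\tau/M-\xi/\ell')a\bigr)+\sum_{a=1}^{(\ell'-1)/2}e\bigl((\tau/M+\xi/\ell')a\bigr).
\]
A geometric sum with ratio $e(\theta)$ and at most $\ell'$ terms has absolute value at most $\min\{\ell',1/(2\|\theta\|)\}$, where $\|\theta\|$ is the distance from $\theta$ to $\ZZ$. As $\xi$ varies, the frequencies in each sum are spaced $1/\ell'$ apart. So each sum contributes at most $\ell'(3+\ln\ell')$ in total, which gives the second bound. For $\tau\ne0$ and $\xi=0$, we get $|\widehat w(0)|\le(1+M)/\ell'\le3q^{-1/16}\le q^{-1/20}$.
\end{proof}

\begin{proposition}\label{prop:bias}
Let $P\colon\Aff^N\to\Aff^n$ be a polynomial map over $\FF_q$ of degree at most $d$, and let $\Omega$ be as in Proposition~\ref{prop:open}. For every nonzero $\boldsymbol\rho\in(\ZZ/M\ZZ)^{16N}$,
\[
\Bigl|\sum_{\by\in\Omega(\FF_q)}e\bigl(\langle\boldsymbol\rho,\Ext_0(P(\by))\rangle/M\bigr)\Bigr|\le K^{O(N)}q^{N-t/2}.
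\]
\end{proposition}
\begin{proof}
Let $\Phi=\varphi\circ P$ and $\tau_i=\sum_j\rho_ji^j\in\ZZ/M\ZZ$. The summand is $\prod_ie(\tau_i\,\mathsf{lg}_i(\Phi_i(\by))/M)$. The $\tau_i$ are the values of a nonzero polynomial of degree less than $16N$ at $h=40N$ distinct points. So at least $24N$ of them are nonzero.

Let $\widehat w_i^{\,\epsilon}$ be the coefficients given by Lemma~\ref{lem:fourier} for $\tau_i$ and $\ell_i^\epsilon$. Since exactly two points lie above each $z\in\FF_q$,
\[
e(\tau_i\,\mathsf{lg}_i(z)/M)=\frac12\sum_{\epsilon\in\{+,-\}}\ \sum_\xi\widehat w_i^{\,\epsilon}(\xi)\sum_{\substack{R\in E_i^\epsilon(\FF_q)\\x(R)=z}}e\bigl(\xi g_i^\epsilon(R)/\ell_i^\epsilon\bigr).
\]
Multiply these identities over $i$ and sum over $\by$. The sum in the proposition becomes the average, over all $(\epsilon_1,\dots,\epsilon_h)\in\{+,-\}^h$, of
\begin{equation}\label{eq:expand}
\sum_{\boldsymbol\xi}S(\boldsymbol\xi)\prod_{i=1}^h\widehat w_i^{\,\epsilon_i}(\xi_i).
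\end{equation}
Here $S(\boldsymbol\xi)$ is the sum of Proposition~\ref{prop:sum} for the curves $E_i^{\epsilon_i}$ and the characters $\chi_i(R)=e(\xi_ig_i^{\epsilon_i}(R)/\ell_i^{\epsilon_i})$. Fix the signs, and split~\eqref{eq:expand} according to the size of $I=\{i:\xi_i\ne0\}$.

Suppose that $|I|\ge2N$. For $i\in I$ the character $\chi_i$ has order $\ell_i^{\epsilon_i}$, and these are distinct primes. By Proposition~\ref{prop:open}, Proposition~\ref{prop:sum} applies with $\Delta=K^{O(1)}$, and gives $|S(\boldsymbol\xi)|\le K^{O(N)}q^{N-t/2}$. The absolute values of the coefficients in~\eqref{eq:expand} sum to at most $(10\log q)^h=K^{O(N)}$. So these terms contribute at most $K^{O(N)}q^{N-t/2}$.

Suppose that $|I|<2N$. We use the trivial bound $|S(\boldsymbol\xi)|\le2^hq^N$. At least $22N$ indices have $\tau_i\ne0$ and $\xi_i=0$. Hence, for a fixed $I$, the absolute values of the coefficients sum to at most $(10\log q)^{2N}q^{-22N/20}$. There are at most $2^h$ sets $I$, so these terms contribute at most $K^{O(N)}$. Since $t\le N$, the proposition follows.
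\end{proof}

We prove the main theorem in a form that allows the source to have heavy points, as in the robust extractors of~\cite{BKMO26}. Theorem~\ref{thm:intro} is the case in which there are none.

\begin{theorem}\label{thm:main}
Let $\bX$ be any degree-$d$ polynomial source on $\FF_q^n$, and let $\mathcal H=\{\bx:\Pr[\bX=\bx]>q^{-k}\}$. Then for every $A\subseteq\{0,1\}^m$,
\[
\Pr[\bX\notin\mathcal H\text{ and }\Ext(\bX)\in A]\le|A|\,2^{-m}+q^{-\delta k/12}.
\]
\end{theorem}
\begin{proof}
Let $\bX$ be sampled by $P_0\colon\FF_q^r\to\FF_q^n$. Choose a uniformly random affine map from $\FF_q^N$ to $\FF_q^r$, and let $P$ be its composition with $P_0$. Then $P$ has degree at most $d$. Over the choice of $P$, the values $P(\by)$ for $\by\in\FF_q^N$ are pairwise independent copies of $\bX$. For a uniform $\by$, put
\[
\mathrm{col}(P)=\sum_{\bx\notin\mathcal H}\Pr_{\by}[P(\by)=\bx]^2 .
\]
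By pairwise independence,
\[
\mathbb E_P[\mathrm{col}(P)]\le q^{-N}+\sum_{\bx\notin\mathcal H}\Pr[\bX=\bx]^2\le2q^{-k}.
\]
For each $P$, fix a set $\Omega_P$ as in Proposition~\ref{prop:open}. We bound separately the contributions of $\by\notin\Omega_P$ and of $\by\in\Omega_P$.

Outside $\Omega_P$, the map $P$ takes at most $q^{(1-2\gamma)k}$ values. By the Cauchy--Schwarz and Jensen inequalities,
\begin{equation}\label{eq:outside}
\Pr_{P,\by}[\by\notin\Omega_P\text{ and }P(\by)\notin\mathcal H]\le\mathbb E_P\sqrt{q^{(1-2\gamma)k}\,\mathrm{col}(P)}\le2q^{-\gamma k}.
\end{equation}

Now fix $P$. Let $A_0\subseteq(\ZZ/M\ZZ)^{16N}$ be the preimage of $A$ under the reduction modulo $2^m$. By~\eqref{eq:M} and the equality $\delta=11\gamma$, its density is at most
\[
|A|\,2^{-m}+2^m/M^{16N}\le|A|\,2^{-m}+q^{-\gamma k}.
\]
Apply Lemma~\ref{lem:xor} to the measure $\mu(\cdot)=\Pr_{\by}[\by\in\Omega_P\text{ and }\Ext_0(P(\by))\in\cdot\,]$. By Proposition~\ref{prop:bias} we may take $\beta=K^{O(N)}q^{-t/2}$. Since $t>(1-4\gamma)k$, \eqref{eq:M} gives
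\[
\beta M^{8N}\le K^{O(N)}q^{-(1-4\gamma)k/2+(1-10\gamma)k/2}=K^{O(N)}q^{-3\gamma k}\le q^{-\gamma k}.
\]
Therefore
\begin{equation}\label{eq:inside}
\Pr_{\by}[\by\in\Omega_P\text{ and }\Ext(P(\by))\in A]\le|A|\,2^{-m}+2q^{-\gamma k}.
\end{equation}
Average~\eqref{eq:inside} over $P$ and add~\eqref{eq:outside}. The total error is $4q^{-\delta k/11}$, which is at most $q^{-\delta k/12}$ when $C$ is large.
\end{proof}

\section{Sources of Given Rank}

In this section we derive Corollary~\ref{cor:rank}. It is enough to show that a source of large rank puts little mass on heavy points.

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Apply Theorem~\ref{thm:main} with $\delta/2$ in place of $\delta$ and with $k=(1-\delta/2)\kappa\ge3\kappa/4$. The output length is at least $\lfloor(1-\delta)\kappa\log q\rfloor$, and we discard any extra bits. The error term of the theorem is at most $q^{-\delta\kappa/32}$. It remains to show that $\Pr[\bX\in\mathcal H]\le2\kappa d/q$.

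Let $\bX=P(\by)$, and let $J$ be a nonzero $\kappa\times\kappa$ minor of the Jacobian of $P$. By the Schwartz--Zippel lemma, $\Pr[J(\by)=0]\le\kappa d/q$. Fix $\bx\in\FF_q^n$, and fix all the variables except the $\kappa$ that index the minor. The solutions of $P(\by)=\bx$ with $J(\by)\ne0$ are then isolated, so there are at most $d^\kappa$ of them by Lemma~\ref{lem:bezout}. Hence, when $C$ is large,
\[
\Pr[\bX=\bx\text{ and }J(\by)\ne0]\le(d/q)^\kappa\le q^{-k}/2 .
\]
For $\bx\in\mathcal H$, it follows that $\Pr[\bX=\bx]\le2\Pr[\bX=\bx\text{ and }J(\by)=0]$. Summing over $\bx\in\mathcal H$ gives the required bound.
\end{proof}

\section*{AI Usage}
This paper, including its proofs, was written by an AI system.

\end{document}
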